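# Rational points with full orthogonal monodromy on hermitian orthogonal Shimura varieties of non-abelian type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a model over a number field $K$ of a compact Shimura variety of type $D_n$ with $n\ge5$. The real forms ${\bf SO}^*(2n)$ and ${\bf SO}(2n-2,2)$ may occur together, in which case $Y$ is not of abelian type. We prove that only finitely many points of $Y(K)$ have a Galois representation with Zariski dense image in ${\bf PO}_{2n}$. For $n$ odd we get Shimura varieties of non-abelian type which have, over each real number field of definition, only finitely many points of big monodromy.

## 1. Introduction

Let $F$ be a totally real number field and let $B$ be a quaternion $F$-algebra. Let $V$ be a free right $B$-module of rank $n\ge5$ endowed with a non-degenerate skew-hermitian form. It defines $F$-forms ${\bf Spin}(V)$, ${\bf SO}(V)$, ${\bf PSO}(V)$, and ${\bf PO}(V)$ of ${\bf Spin}_{2n}$, ${\bf SO}_{2n}$, ${\bf PSO}_{2n}$, and ${\bf PO}_{2n}$. The last group has two connected components and is the automorphism group of ${\bf PSO}(V)$.

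**1.1. The three real types.** The group ${\bf SO}(V)$ gives rise to Shimura varieties when at each real place of $F$ it is one of:

**(a)** the compact group ${\bf SO}(2n)$;

**(b)** the group ${\bf SO}(2n-2,2)$;

**(c)** the group ${\bf SO}^*(2n)$, which occurs exactly where $B$ ramifies.

If both (b) and (c) occur, these Shimura varieties are not of abelian type (see [5, Subsect. 2.3]). The conjectures of Bombieri and Lang predict that the compact ones of torsion-free level have finitely many points over each number field. Following Faltings, one divides this prediction into three problems.

**(i)** Show that the rational points give finitely many Galois representations.

**(ii)** Show that points with the same Galois representation are related by Hecke correspondences.

**(iii)** Bound the degrees of these correspondences.

For irreducible representations, (i) is easy. Faltings' solutions of (ii) and (iii) use products and quotients of abelian varieties, and here there are no abelian varieties.

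**1.2. Previous works.**

**1.2.1.** Vasiu [28] constructed integral canonical models in mixed characteristic $(0,2)$ for PEL Shimura varieties of type (c). A main obstacle there is that the orthogonal group is disconnected. Integral canonical models are now known in the abelian type case at all hyperspecial primes [11], [12], and for all Shimura varieties at large primes [1], [16].

**1.2.2.** In the abelian type case, the finiteness of integral points follows from Faltings' theorem [9] (see [26]). The Chudnovskys [3] and Masser–Wüstholz [17] proved isogeny theorems by transcendence methods on the abelian varieties themselves.

**1.2.3.** Without abelian varieties, one has sparsity results [2], [7], which bound the number of points of given height. One also has the non-density method of Lawrence–Venkatesh [15]. That method needs the period image to have large codimension in its flag variety, and for a Shimura variety this codimension is $0$.

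**1.3. Standard orthogonal situations.** We consider data $(V,Y,K,\rho)$ subject to three axioms.

**(i)** At each real place ${\bf SO}(V)$ is of type (a), (b), or (c), and the types (a) and (c) occur. Let $X$ be the associated hermitian symmetric domain, with any of its invariant complex structures.

**(ii)** $Y$ is a variety over a number field $K\subset{\bf C}$ with $Y({\bf C})=\Gamma\backslash X$, where $\Gamma\subset{\bf Spin}(V)(F)$ is a torsion-free congruence subgroup. Thus $Y$ is smooth and projective, with ample canonical bundle.

**(iii)** $k$ is the completion of $F$ at a place $\lambda$ of odd residue characteristic $\ell$ at which $B$ splits, and $\rho:\pi_1(Y)\to{\bf PO}(V)(k)$ is a continuous homomorphism which extends the natural one on $\Gamma$.

A point $x\in Y(K)$ defines, up to conjugation, a homomorphism
$$\rho_x:{\rm Gal}(\bar{\bf Q}/K)\to{\bf PO}(V)(k).$$
We call $x$ *generic* if the image of $\rho_x$ is Zariski dense in ${\bf PO}(V)_k$.

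**1.4. Main Theorem.** *In each standard orthogonal situation, $Y(K)$ has only finitely many generic points.*

The next result provides situations with many generic points.

**1.4.1. Proposition.** *Let $n$ be odd. Assign types to the real places of $F$ in any way allowed by 1.3 (i). There is a standard orthogonal situation with these types and with $K\subset{\bf R}$ such that:*

**(a)** *for each number field $K'$ with $K\subset K'\subset{\bf R}$, a point $x\in Y(K')$ is generic as soon as the Zariski closure of ${\rm Im}(\rho_x)$ contains ${\bf PSO}(V)_k$;*

**(b)** *as $K'$ varies, these generic points form a Zariski dense subset of $Y$.*

**1.4.2. Scope.** To our knowledge, the Main Theorem is the first finiteness theorem for points of big monodromy on Shimura varieties of non-abelian type. It does not give the full Bombieri–Lang prediction for $Y$, for two reasons.

- It omits the points of smaller connected monodromy. Conjecturally these lie on proper special subvarieties.
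- It needs the Galois group to meet the second component of ${\bf PO}(V)$. It says nothing once $K$ contains the quadratic extension cut out by $\pi_1(Y)\to{\bf PO}(V)/{\bf PSO}(V)$.

**1.4.3. On the new ideas and contents.** We run a transcendence argument on a larger Shimura variety, attached to $V\oplus W$.

**(i)** A Frobenius element in the second component has the eigenvalues $1$ and $-1$, on a plane $P$. Put a basic point on the $W$ side. Tate's argument [24], in the form used by Kisin [13], then produces a lattice in ${\bf Spin}(P\oplus W)$ which acts on a residue disc of an integral model. This lattice plays the role of the group law of an abelian variety.

**(ii)** Two points with the same Galois representation have matched level structures. At a level of index $R$ this gives $R^2$ unknowns against about $R$ conditions. We build enough sections at a cost that is polynomial in $\log R$.

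**(iii)** A $p$-adic Schwarz lemma propagates the vanishing of such a section to a whole Hecke orbit. This gives an isogeny estimate which is polynomial in the height, and so settles 1.1 (ii) and (iii) together for a subsequence of the points.

Sections 2 and 3 contain tools on heights and on lattices. Section 4 sets up the integral models and states the isogeny estimate. Section 5 constructs the auxiliary section. Section 6 completes the proofs.

## 2. Analytic preliminaries

The first lemma is a form of Serre's Schwarz lemma [22].

**2.1. Lemma.** *Let $f=\sum c_\nu u^\nu\in{\bf C}_p[[u_1,\dots,u_d]]$ with $|c_\nu|\le|p|^{|\nu|}$. If $f$ vanishes on a subset of ${\bf Z}_p^d$ that surjects onto $({\bf Z}/p^r)^d$, then $|f(0)|\le|p|^{p^r}$.*

*Proof:* Let $Q$ be the part of $f$ of degree $<p^r$. Then $|f-Q|\le|p|^{p^r}$ on ${\bf Z}_p^d$. Write $Q=\sum a_\nu\prod_i\binom{u_i}{\nu_i}$, so that $\sup_{{\bf Z}_p^d}|Q|=\max|a_\nu|$. Modulo $p$, these binomial coefficients depend only on $u$ modulo $p^r$. Hence the supremum is attained on the given subset. $\square$

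Adelic metrics are assumed to be bounded at each place and to come from a model at almost all places. We write $n_v$ for the weights in the product formula.

**2.2. Lemma.** *Let $Z$ be a smooth, projective, geometrically connected variety over a number field, and let $\mathcal N$ be an adelically metrized line bundle on $Z$. Let $\mathfrak B$ be a polydisc, at a finite place $\mathfrak p$, centered at a rational point $w$. There is a constant $c$ such that, for each metrized line $\mathfrak l$ over the number field, each $e\ge1$, and each non-zero $s\in H^0(Z,\mathcal N^e)\otimes\mathfrak l$,*
$$n_{\mathfrak p}\log\sup_{\mathfrak B}|s|_{\mathfrak p}+\sum_{v\ne\mathfrak p}n_v\log\sup_Z|s|_v\ \ge\ -ce-\deg\mathfrak l .$$

*Proof:* The order of $s$ at $w$ is $O(e)$, as one sees by restricting to a general complete intersection curve through $w$. Fix local coordinates and a local generator of $\mathcal N$ at $w$. Take a non-zero Taylor coefficient of $s$ of lowest order; it lies in $\mathfrak l$. By Cauchy's inequality, its norm at $v$ is at most $c_v^e$ times the supremum occurring in the statement. Here $c_v=1$ for almost all $v$. The product formula concludes. $\square$

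**2.3. Lemma.** *Let $Z$ be a smooth, projective, geometrically connected variety over a number field, with ample canonical bundle. Let $h$ be a height for this bundle. There is a constant $c$ with the following property. If $p_1,p_2:Z'\to Z_{\bar{\bf Q}}$ are finite étale, $Z'$ is connected, and the Galois closure of $p_2$ has degree $e$, then*
$$h(p_1(z))\le h(p_2(z))+c(1+\log e)\qquad\text{for all }z\in Z'(\bar{\bf Q}).$$

*Proof:* Let $d=\dim Z$. Choose a very ample power of the canonical bundle, say the $\nu$-th. Choose a basis $s_0,s_1,\dots$ of its sections such that $s_0,\dots,s_d$ have no common zero. The functions $t_j=s_j/s_0$ with $1\le j\le d$ define a finite map $Z\to{\bf P}^d$. Let $e'$ be the degree of the Galois closure of its composite with $p_2$. Then $\log e'\ll1+\log e$.

The $p_1^*s_i$ and the $p_2^*s_j$ are sections of the same bundle on $Z'$. It suffices to prove
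$$|p_1^*s_i|_v\le c_v\max(1,|e'|_v^{-2d\nu})\max_{j\le d}|p_2^*s_j|_v,$$
with $c_v$ depending only on $Z$ and equal to $1$ for almost all $v$. At infinite places this holds because finite étale maps preserve the Kähler–Einstein metric.

Let $v$ be finite and put $f=p_1^*s_i/p_2^*s_0$. The $r$-th coefficient of the characteristic polynomial of $f$ over $\bar{\bf Q}(t)$ is a polynomial of degree $\le r$. So it suffices to bound $f$ at the absolute values that extend the $v$-adic Gauss norm.

We have $s_0=g\,(dt_1\wedge\dots\wedge dt_d)^{\otimes\nu}$ for a fixed function $g$. At these absolute values $|g|$ is bounded below, and it is $1$ for almost all $v$. Using a suitable standard affine chart, $p_1^*s_i$ is a fixed polynomial expression in functions of absolute value $\le1$ and their differentials. Thus it suffices to show that each $\partial=\partial/\partial t_j$ has operator norm $\le|e'|_v^{-2}$.

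Extend scalars to ${\bf C}_v$ and complete. On the rational function field the norm of $\partial$ is at most $1$, and unramified extensions do not increase it. As inertia groups are solvable, the rest of the Galois closure is a tower of Kummer extensions $y^r=a$ of prime degrees $r$. In such an extension, averaging over the Galois group gives $|f_iy^i|\le|r|^{-1}|\sum_{i<r}f_iy^i|$. Moreover $\partial y/y=\partial a/(ra)$. So the norm of $\partial$ is multiplied by at most $|r|^{-2}$. $\square$

**2.4. Results we quote.**

**(a)** (Oh [20].) Let $I$ be the group of $k$-points of a spin group of $k$-rank $\ge3$, and let $C\subset I$ be a compact open subgroup. There is $\epsilon_0>0$ such that
$$|\langle\gamma\psi,\psi\rangle|\ll\|\gamma\|^{-\epsilon_0}\|\psi\|^2,$$
uniformly for $C$-fixed vectors $\psi$ in unitary representations of $I$ without non-zero invariant vectors. Here $\|\gamma\|$ is the norm in the standard representation.

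**(b)** (Ratner [21], Tomanov [25].) Let ${\bf H}$ be an anisotropic semisimple ${\bf Q}$-group. Let $\xi$ be the class of an element $g$ in the quotient of ${\bf H}({\bf R})\times{\bf H}({\bf Q}_\ell)$ by an arithmetic lattice.

- If $u$ is a one-parameter unipotent subgroup of ${\bf H}({\bf Q}_\ell)$, then $\xi$ is a limit of points $\xi u(t)$ with $|t|\to\infty$.
- If $U$ is generated by such subgroups, there is a ${\bf Q}$-subgroup ${\bf L}$ with $gUg^{-1}\subset{\bf L}({\bf Q}_\ell)$ such that the closure of $\xi U$ contains the image of ${\bf L}({\bf R})^+g$.

**(c)** (Ax–Lindemann, Ullmo–Yafaev [27].) In a compact Shimura variety, the Zariski closure of the image of an irreducible algebraic subvariety of the symmetric domain is weakly special. That is, it is the image of an orbit ${\bf M}({\bf R})^+z$, where ${\bf M}$ is a semisimple ${\bf Q}$-subgroup normalized by the Hodge homomorphism of $z$.

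**(d)** (Clozel–Oh–Ullmo [4], Gorodnik–Maucourant–Oh [10].) Let ${\bf H}$ be an absolutely simple adjoint $F$-group that is non-compact at some real place. For $\theta\in{\bf H}(F)^+$, let ${\rm den}(\theta)$ be the least common denominator of the matrices of ${\rm Ad}(\theta)^{\pm1}$ in a fixed ${\bf Q}$-basis. On the functions of mean zero on a fixed congruence quotient of the symmetric space, the normalized Hecke operator of $\theta$ has $L^2$-norm $\ll{\rm den}(\theta)^{-\epsilon}$ for some $\epsilon>0$.

## 3. Lattices

Let $O$ be the ring of integers of $k$, let $\pi$ be a uniformizer, and let $q=|O/\pi|$. Morita equivalence turns $V\otimes_Fk$ into a quadratic space $V_\lambda$ of dimension $2n$.

By weak approximation we choose a skew-hermitian $B$-module $W$ of rank $n+4$ such that $V^\sharp:=V\oplus W$ has the same type as $V$ at each real place and $V^\sharp_\lambda$ is split. Let $G_V$, $G_W$, and $G$ be the groups of $k$-points of the spin groups of $V$, $W$, and $V^\sharp$.

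Let $\Lambda_0\subset V^\sharp_\lambda$ be the lattice spanned by a hyperbolic basis $u_i,u_i^*$, with $1\le i\le2n+4$. Let $C_0\subset G$ be its stabilizer. Let $\delta\in G$ multiply $u_i$ by $\pi$ and $u_i^*$ by $\pi^{-1}$ for $i\le2n$, and fix the other basis vectors. For a lattice $L\subset V_\lambda$ let
$$\Omega(L):=\{g\in G\mid g\Lambda_0\cap V_\lambda=L\}.$$

We will use the following observation twice. In a self-dual lattice of $V^\sharp_\lambda$, a primitive sublattice of corank $2n$ contains an orthogonal sum of three hyperbolic planes over $O$. Indeed, its reduction modulo $\pi$ has dimension $2n+8$ and a radical of dimension at most $2n$.

Part (b) of the next lemma is a wavefront property in the sense of [8].

**3.1. Lemma.** *Fix a compact open subgroup $C_W\subset G_W$. For each $L$ there are $g_L\in G$ and an open subgroup $C_L\subset C_0$ such that for all large $a$:*

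**(a)** $\Omega(\pi^aL)=G_Wg_L\delta^aC_0$;

**(b)** $C_Lg_L\delta^aC_0\subset C_Wg_L\delta^aC_0$.

*Proof:* Let $e_1,\dots,e_{2n}$ be a basis of $L$. By Witt's theorem, and as $W_\lambda$ is isotropic, there is $g_L\in G$ with
$$g_L^{-1}e_i=u_i+\tfrac12\sum_j\langle e_i,e_j\rangle u_j^*.$$
For $a$ large, $\delta^{-a}g_L^{-1}$ embeds $\pi^aL$ primitively in $\Lambda_0$. So $g_L\delta^a\in\Omega(\pi^aL)$.

Any two primitive isometric embeddings of $\pi^aL$ differ by an isometry of $\Lambda_0$, by Witt's theorem over local rings [14]. Using a hyperbolic plane in the orthogonal complement, we can make its determinant and spinor norm trivial. It then lifts to $C_0$. As $G_W$ is the pointwise stabilizer of $V_\lambda$, (a) follows.

Let $Q\subset G$ be the stabilizer of $U^*=\langle u_1^*,\dots,u_{2n}^*\rangle$. Then $\delta^{-a}(Q\cap C_0)\delta^a\subset C_0$ for $a\ge0$. The space $g_LU^*$ pairs perfectly with $V_\lambda$, so it is the graph of an anti-isometric embedding $V_\lambda\to W_\lambda$. Such graphs form an open $G_W$-orbit among the isotropic subspaces of dimension $2n$. Hence $C_Wg_L(Q\cap C_0)g_L^{-1}$ contains an open subgroup $C_L$ of $C_0$. This proves (b). $\square$

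Let $P\subset V_\lambda$ be a non-degenerate plane and let $P^\perp$ be its orthogonal complement in $V_\lambda$. Put
$$I:={\bf Spin}(P\oplus W_\lambda)(k).$$
We call two lattices $L,L'$ of $V_\lambda$ *$P$-linked* if $L\cap P^\perp=L'\cap P^\perp$.

**3.2. Lemma.** *Let $L,L'$ be $P$-linked. For $a$ large and $g\in\Omega(\pi^aL')$ there are at least $q^{a/2}$ elements $\gamma_\beta\in I$ such that*
$$\gamma_\beta g\in g_L\delta^aC_0\qquad\text{and}\qquad\|\gamma_{\beta'}\gamma_\beta^{-1}\|\gg q^a\ \text{ for }\beta\ne\beta'.$$
*The implied constant is independent of $a$ and $g$.*

*Proof:* Put $\Lambda=g\Lambda_0$ and write $L=(L\cap P^\perp)\oplus Oe_1\oplus Oe_2$. We have $\Lambda\cap P^\perp=\pi^a(L\cap P^\perp)$. Choose in $\Lambda\cap W_\lambda$ a sum $M$ of three hyperbolic planes, with hyperbolic basis $v_i,v_i^*$.

The projection of $\Lambda$ to $P^\perp$ is the dual lattice of $\Lambda\cap P^\perp$. So for $a$ large there are $y_1^0,y_2^0\in\Lambda$ with the same projections to $P^\perp$ as $\pi^ae_1,\pi^ae_2$. We can take them orthogonal to $M$. Put
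$$y_i=y_i^0+v_i+\tfrac12\sum_{j=1}^2\big(\pi^{2a}\langle e_i,e_j\rangle-\langle y_i^0,y_j^0\rangle\big)v_j^*.$$
For $\beta\in O$ put
$$y_1(\beta)=y_1+\beta(v_3+v_3^*)-\beta^2v_1^*,\qquad y_2(\beta)=y_2.$$

The map which is the identity on $P^\perp$ and sends $\pi^ae_i$ to $y_i(\beta)$ is an isometric embedding of $V_\lambda$. It takes $\pi^aL$ onto a primitive sublattice of $\Lambda$. By Witt's theorem it is the restriction of $\gamma_\beta^{-1}$ for some $\gamma_\beta\in I$, and then $\gamma_\beta g\in\Omega(\pi^aL)$. By Lemma 3.1 (a), we can multiply $\gamma_\beta$ on the left by an element of $G_W$ so that $\gamma_\beta g\in g_L\delta^aC_0$.

Finally,
$$\langle\gamma_{\beta'}\gamma_\beta^{-1}e_1,e_1\rangle=\pi^{-2a}\langle y_1(\beta),y_1(\beta')\rangle=\langle e_1,e_1\rangle-\pi^{-2a}(\beta-\beta')^2.$$
Let $\beta$ run through representatives of $O/\pi^{\lceil a/2\rceil}$. $\square$

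**3.3. Lemma.** *For each $g\in G$ there are a lattice $L$ and a one-parameter unipotent subgroup $u$ of $G$ such that $gu(t)\in\Omega(t^{-1}L)$ whenever $|t|$ is large.*

*Proof:* By the proof of Lemma 3.1, some isotropic subspace $U$ of dimension $2n$ pairs perfectly with $g^{-1}V_\lambda$. A non-degenerate element of $\bigwedge^2U$ defines $D\in{\rm Lie}(G)$ with $D^2=0$ and kernel $U^\perp$. So $Dg^{-1}$ is injective on $V_\lambda$. Take $u(t)=\exp(tD)$ and $L=\{v\in V_\lambda\mid Dg^{-1}v\in\Lambda_0\}$. For $|t|$ large, the second term of $(gu(t))^{-1}v=g^{-1}v-tDg^{-1}v$ dominates for every $v\neq0$. $\square$

## 4. Integral models and basic properties

**4.1. Towers.** Let $X\times X_W\hookrightarrow X^\sharp$ be the holomorphic embedding of the symmetric domains of $V$, $W$, and $V^\sharp$. Choose sufficiently small, compatible levels away from $\lambda$. They define torsion-free groups $\Delta_V,\Delta_W,\Delta$ of $F$-points of the three spin groups, and towers
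$$\tilde Y=\Delta_V\backslash(X\times G_V),\qquad\tilde Y_W=\Delta_W\backslash(X_W\times G_W),\qquad\tilde S=\Delta\backslash(X^\sharp\times G).$$
By strong approximation the towers are connected. Compact subgroups act freely on them. There is a $G_V\times G_W$-equivariant map $j:\tilde Y\times\tilde Y_W\to\tilde S$.

Choose open pro-$\ell$ subgroups $C_V\subset G_V\cap C_0$ and $C_W\subset G_W\cap C_0$. Put
$$Y_1=\tilde Y/C_V,\qquad Y_W=\tilde Y_W/C_W,\qquad S=\tilde S/C_0.$$
These are smooth projective varieties, and we can assume that $Y_1$ is an étale cover of $Y$.

Let $\omega$ be a very ample power of the canonical bundle of $S$. Its pull-back to $Y_1\times Y_W$ is a homogeneous bundle, so it has the form $\omega_1\boxtimes\omega_2$. Let $\mathcal E$ be the filtered flat bundle on $S$ attached to the adjoint representation. Its period map is an immersion. Both $\omega$ and $\mathcal E$ are $G$-equivariant on $\tilde S$.

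All these objects, including the group actions, are defined over a number field $K_1\supset K$. For the adjoint groups this is the theory of canonical models [19], as the adjoint towers at $\lambda$ have finitely many components. Our towers are finite covers of such components. Since each acting group is generated by a compact open subgroup and finitely many elements, passing to them costs only a finite extension. By the Chevalley–Weil theorem we can also assume that all points of $Y_1$ above $Y(K)$ are $K_1$-rational.

Next we spread out the varieties, the bundles, and the finitely many Hecke correspondences given by those generators. Composing these correspondences, we get an integer $N$ with the following property. After inverting $N$, the towers extend to pro-étale covers of smooth projective models, compatibly with $j$, the group actions, $\omega$, and $\mathcal E$. We enlarge $N$ so that $\rho$ also extends over a smooth projective model of $Y$, and so that a fixed basis of $H^0(S,\omega)$ is integral. We fix adelic metrics which are the model metrics away from $N$.

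A point $\tilde x\in\tilde Y(\bar{\bf Q})$ above $x\in Y(K)$ singles out a representative $\rho_{\tilde x}$ of $\rho_x$, with values in the compact group ${\rm Im}(\rho)$. On ${\rm Gal}(\bar{\bf Q}/K_1)$ it takes values in $C_V$, which injects into ${\bf PSO}(V)(k)$, and
$$\sigma(\tilde x)=\tilde x\,\rho_{\tilde x}(\sigma).$$
This holds because the geometric monodromy has trivial centralizer in ${\bf PO}(V)$, so its arithmetic extension is unique.

**4.2. A sequence of points.** Until Subsection 6.4 we assume that $Y(K)$ contains infinitely many distinct generic points $x_i$. We pass to subsequences freely.

The representations ${\rm Ad}\circ\rho_{x_i}$ are absolutely irreducible and unramified outside $N$. By Faltings' lemma [6, Thm. 3.1], they are determined by the traces of a fixed finite set of Frobenius elements. These traces depend only on the reductions of $x_i$. So we can assume that all the ${\rm Ad}\circ\rho_{x_i}$ are isomorphic. An intertwiner normalizes ${\bf PSO}(V)_k$, whose automorphism group is ${\bf PO}(V)_k$. Hence all the $\rho_{x_i}$ are ${\bf PO}(V)(k)$-conjugate to one homomorphism $\rho_*$.

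Consider the elements of the second component which lift, over $\bar k$, to an isometry with eigenvalues
$$1,\ -1,\ \alpha_1^{\pm1},\dots,\alpha_{n-1}^{\pm1},$$
where no $\alpha_r$ and no $\alpha_r\alpha_s^{\pm1}$ with $r\ne s$ is a root of unity. Only finitely many roots of unity have bounded degree over $k$, so this is a non-empty Zariski open condition. By Chebotarev's theorem, it holds for the image under $\rho_*$ of a Frobenius element at some place of $\bar{\bf Q}$ above a prime $p\nmid N$. We fix this place and denote it, and its restrictions, by $\mathfrak p$.

We can assume that the $x_i$ have the same reduction at $\mathfrak p$. Choose lifts $\xi_i\in\tilde Y(\bar{\bf Q})$ with the same reduction. Then $\varphi:=\rho_{\xi_i}({\rm Frob}_{\mathfrak p})$ does not depend on $i$.

Let $P\subset V_\lambda$ be the plane on which $\varphi$ has the eigenvalues $\pm1$. As ${\rm Ad}(\varphi)$ is $-1$ on $\mathfrak{so}(P)$, the identity component of the centralizer of $\varphi$ is the image of a maximal torus of ${\bf Spin}(P^\perp)$. Let $T$ be the group of $k$-points of this torus. With $I$ as in Section 3,
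$$T\text{ commutes with }I.\tag{1}$$

Write $\rho_{\xi_i}=t_i\rho_*t_i^{-1}$. The $t_i$ conjugate the order spanned by ${\rm Ad}\circ\rho_*$ into a fixed order, so they are bounded. We can assume that $t_i\to t_\infty$. Then $t_it_\infty^{-1}$ commutes with $\varphi$ and tends to $1$. For $i$ large it lifts to some $\tau_i\in T\cap C_V$. Put
$$\tilde x_i:=\xi_i\tau_i.$$
Then $\rho_{\tilde x_i}$ is independent of $i$. Let $\varrho:{\rm Gal}(\bar{\bf Q}/K_1)\to C_V$ be its restriction.

From now on $x_i$ denotes the image of $\tilde x_i$ in $Y_1(K_1)$. We can assume that the $x_i$ converge $\mathfrak p$-adically to a point $x_\infty$.

**4.3. Tate's argument.** By weak approximation, ${\bf PSO}(W)$ has a maximal torus that is anisotropic at all places above $\infty$ and $p$. It defines a special point $\tilde w\in\tilde Y_W(\bar{\bf Q})$, with image $w\in Y_W$. By the reciprocity law, the Weil group at $\mathfrak p$ acts on $\tilde w$ through the $p$-adic points of this torus. These form a compact group and the level at $p$ is fixed, so the orbit of $\tilde w$ is finite. We enlarge $K_1$ so that $w$ is rational and the decomposition group at $\mathfrak p$ fixes $\tilde w$.

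Let $\bar y$ be the common reduction of the points $j(\xi_i,\tilde w)$.

**4.3.1. Lemma.** *For each open subgroup $T_1\subset T\cap C_V$, the stabilizer $\Theta$ of $\bar y$ in $T_1\times I$ is discrete and cocompact.*

*Proof:* It is discrete because $C_0$ acts freely. The Frobenius of $K_1$ at $\mathfrak p$ sends $\bar y$ to $\bar y\varphi_1$, where $\varphi_1\in C_V$ maps to an even power of $\varphi$. As $C_V$ is pro-$\ell$, the element $\varphi_1$ fixes $P\oplus W_\lambda$. On $P^\perp$ it has distinct eigenvalues different from $1$. So $T_1\times I$ is open in the centralizer $Z$ of $\varphi_1$ in $G$.

For $z\in Z$, the image of $\bar yz$ in the special fibre of $S$ is rational over the residue field of $\mathfrak p$. Suppose $z,z'\in Z$ give the same point, so $\bar yz=\bar yz'\kappa$ with $\kappa\in C_0$. Applying Frobenius, and using that $C_0$ acts freely, we get $\kappa\in Z$. Thus ${\rm Stab}_Z(\bar y)\backslash Z/(Z\cap C_0)$ is finite. A cocompact lattice meets an open subgroup in a cocompact lattice. $\square$

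Let ${\bf D}$ be the residue disc of $\bar y$. It maps isomorphically onto a residue disc of $S$, and $\Theta$ acts on it. Similarly, we identify the residue discs of $w$ and $\tilde w$.

**4.3.2. Lemma.** *After discarding finitely many $x_i$, there is a closed polydisc $\mathfrak B$ of radius $<1$ around $w$ with the following property. For each $T_1$ there are a subgroup $\Theta_0\subset\Theta$ of finite index and a map ${\bf u}:\Theta_0\to{\bf Z}_p^d$, with ${\bf u}(1)=0$, such that:*

**(a)** *the fibres of ${\bf u}$ modulo $p^r$ are the $p^{dr}$ cosets of a normal subgroup $\Theta_r$;*

**(b)** *if $\Psi$ is an analytic function on ${\bf D}\times{\bf D}$ with $|\Psi|\le1$, and if $\eta\in\mathfrak B$, then for all $i,i'$ there is a series $f=\sum c_\nu u^\nu$ with $|c_\nu|\le|p|^{|\nu|}$ such that*
$$\Psi\big(j(\xi_i,\eta)\gamma,\ j(\xi_{i'},\eta)\gamma\big)=f({\bf u}(\gamma))\qquad\text{for all }\gamma\in\Theta_0.$$

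*Proof:* As $\Theta$ commutes with $\varphi_1$, its actions on ${\bf D}$ and on $\mathcal E|_{\bf D}$ are defined over the ring of integers of $K_{1,\mathfrak p}$.

On a small polydisc ${\bf D}_0$ around $j(x_\infty,w)$, the horizontal sections of $\mathcal E$ converge. The Hodge filtration then defines an immersion ${\rm per}$ of ${\bf D}_0$ into a polydisc ${\bf D}_1$ of a flag variety. Shrinking both polydiscs, we can assume that ${\rm per}$ has an analytic left inverse ${\rm ret}:{\bf D}_1\to{\bf D}$. Choose $\mathfrak B$, and discard finitely many points, so that all the $j(x_i,\eta)$ lie in ${\bf D}_0$.

The group $\Theta$ acts through finite quotients modulo each power of the maximal ideal at the centre of ${\bf D}$. So a subgroup $\Theta_0$ of finite index preserves ${\bf D}_0$ and acts on the horizontal sections by matrices $m(\gamma)$ over $K_{1,\mathfrak p}$ that are as close to $1$ as we wish. For $\zeta\in{\bf D}_0$ we have
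$$\zeta\gamma={\rm ret}\big({\rm per}(\zeta)\,m(\gamma)\big).$$

The closure of $m(\Theta_0)$ is a compact $p$-adic Lie group. Shrinking $\Theta_0$, we can assume that it is the uniform group $\exp(p^e\mathfrak a)$, where $\mathfrak a\cong{\bf Z}_p^d$ is a Lie lattice and $e$ is large. Put ${\bf u}(\gamma)=p^{-e}\log m(\gamma)$. Then (a) holds. For $e$ large, the map $u\mapsto{\rm ret}({\rm per}(\zeta)\exp(p^eu))$ is analytic on the polydisc of radius $|p|^{-1}$ for every $\zeta\in{\bf D}_0$. This gives (b). $\square$

Let $h$ be a height on $Y_1$ for the canonical bundle. We fix one term $x$ of the sequence and let $x'$ be a varying term. We use the notations $\tilde x,\xi,\tau$ and $\tilde x',\xi',\tau'$ accordingly. Put $H:=h(x')$. By Northcott's theorem, $H\to\infty$.

**4.4. Theorem (isogeny estimate).** *There is a constant $c$ such that, for $H$ large, $x$ and $x'$ are related by the Hecke correspondence of an element $\theta_V\in{\bf PSO}(V)(F)^+$ with ${\rm den}(\theta_V)\le H^c$.*

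**4.4.1. Strategy.** The proof has three steps.

- We construct a non-zero section $\Phi$ on $\tilde S\times\tilde S$ which vanishes on one family of Hecke translates of $(x,x')$ (Subsections 5.1 to 5.3).
- We use $\Theta$ to pass from one family to the next (Subsections 5.4 and 5.5).
- We deduce that $\Phi$ vanishes on a Hecke correspondence, and we bound its denominator by the weight and level of $\Phi$ (Subsections 6.1 to 6.3).

## 5. The auxiliary section

Constants may depend on the data of Section 4 and on the lattices $L,L'$ under discussion. They do not depend on $x'$, on $\Phi$, or on the integers $a,A\ge1$.

**5.1. Sections of small height.** Put
$$C(A)=\bigcap_{i=0}^A\delta^iC_0\delta^{-i},\qquad S_A=\tilde S/C(A),\qquad R=[C_0:C(A)],\qquad b=[C_0:C(1)].$$
We have $2\le[C(i-1):C(i)]\le b$; the lower bound is seen on a root subgroup. So $2^A\le R\le b^A$.

A general point of $\tilde S$ has trivial stabilizer in $G$. Hence the map $S_i\to S$ induced by $\delta^i$ is injective on a general fibre of $S_i\to S_{i-1}$. Therefore we can choose monomials of degree $b$ in the fixed basis of $H^0(S,\omega)$ whose pull-backs by $\delta^i$ form a basis of the sections of $\omega^b$ on that fibre. Taking products over $1\le i\le A$, we get $R$ linearly independent sections of $\omega^{bA}$ on $S_A$. Their exterior products are $R^2$ linearly independent sections on $S_A\times S_A$.

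We call *admissible* a linear combination $\Phi$ of these $R^2$ sections with coefficients in $\{0,\pm1\}$. For $g\in G$ and $\eta\in\tilde Y_W$ put
$$\Phi_g(\eta):=\Phi\big(j(\tilde x,\eta)g,\ j(\tilde x',\eta)g\big).$$
By equivariance of $\omega$, this is a section of $\omega_2^{2bA}\otimes\mathfrak l^{bA}$, where $\mathfrak l=\omega_{1,x}\otimes\omega_{1,x'}$. We have $|\deg\mathfrak l|\ll H$. The section $\Phi_g$ depends only on $gC(A)$.

Since $j$ is equivariant, and since $\tilde x$ and $\tilde x'$ have the same Galois representation,
$$\Phi_{g'g}(\eta)=\Phi_g(\eta g')\ \ (g'\in G_W),\qquad\sigma(\Phi_g)=\Phi_{\varrho(\sigma)g}\ \ (\sigma\in{\rm Gal}(\bar{\bf Q}/K_1)).\tag{2}$$

A fixed element of $G$ changes the metric of $\omega$ by a bounded factor at each place, and preserves it at the finite places prime to $N$. Hence for $g\in C_0g_L\delta^aC_0$,
$$\log\sup|\Phi_g|_v\le c_vA(A+a),\qquad\text{with }c_v=0\text{ for finite }v\nmid N.\tag{3}$$

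We say that $\Phi$ *vanishes on* $\Omega(L)$ if $\Phi_g=0$ for all $g\in\Omega(L)$.

**5.2. Lemma.** *Fix $L$ and an open subgroup $C'\subset C_L$. There is a constant $c$ such that the following holds for $a$ large. Let $\Phi$ be admissible. Suppose that $\log|\Phi_g|_{\mathfrak p}\le-E$ on $\mathfrak B$ for all $g$ in a right $C_0$-invariant subset of $C'g_L\delta^aC_0$ of at least half its measure. If $E\ge cA(A+a+H)$, then $\Phi$ vanishes on $\Omega(\pi^aL)$.*

*Proof:* By (2) and Lemma 3.1 (a), it suffices to treat $g_0\in g_L\delta^aC_0$. Suppose that $\Phi_{g_0}\neq0$. Let $\mathcal O$ be the orbit of $g_0$ in $G/C(A)$ under ${\rm Im}(\varrho)\times C_W$. By (2), and as $\tilde Y_W$ is geometrically connected, the product $s=\prod_{g\in\mathcal O}\Phi_g$ is a non-zero section on $Y_W$ defined over $K_1$.

By Lemma 3.1 (b), the image of $\mathcal O$ in $G/C_0$ contains $C'g_L\delta^aC_0/C_0$. It is contained in $C_0g_L\delta^aC_0/C_0$, and all fibres of $\mathcal O$ over it have the same size. So the hypothesis applies to a proportion at least $1/(2[C_0:C'])$ of the factors of $s$. The other factors have $\mathfrak p$-adic norm at most $1$. Lemma 2.2 and (3) now give
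$$|\mathcal O|\,E\ll|\mathcal O|\,A(A+a+H).$$
This is false if $c$ is large. $\square$

**5.3. Lemma.** *Fix $L$. There is a constant $c$ such that the following holds for $a$ large. If $E$ is an integer with*
$$E\ge cA(A+a+H)\qquad\text{and}\qquad R\ge q^{ca}E^{1+\dim Y_W},$$
*then some non-zero admissible $\Phi$ vanishes on $\Omega(\pi^aL)$.*

*Proof:* The set $C_0g_L\delta^aC_0/C(A)$ has $Rq^{O(a)}$ elements. By (2), the corresponding $\Phi_g$ together form an integral section of a line bundle on a finite étale cover, of that degree, of the model of $Y_W$ at $\mathfrak p$.

Let $\mathfrak m$ be the maximal ideal of this model at the reduction of $w$. Modulo $\mathfrak m^E$, the section takes one of at most $\exp(Rq^{O(a)}E^{1+\dim Y_W})$ values. There are $2^{R^2}$ sections $\Phi$ with coefficients in $\{0,1\}$. For $c$ large, two of them give the same value. Their difference $\Phi$ satisfies $-\log|\Phi_g|_{\mathfrak p}\gg E$ on $\mathfrak B$ for all these $g$. We conclude by Lemma 5.2. $\square$

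**5.4. Proposition.** *Let $L,L'$ be $P'$-linked, where $P'\in{\rm Im}(\varrho)P$. There are constants $c,\epsilon>0$ with the following property. If an admissible $\Phi$ vanishes on $\Omega(\pi^aL)$ and*
$$q^{\epsilon a}\ge cA(A+a+H),\tag{4}$$
*then $\Phi$ vanishes on $\Omega(\pi^aL')$.*

*Proof:* By (2) we can assume that $P'=P$. Taking $c$ large forces $a$ to be large. Put $C'=C_L\cap C_{L'}$. Choose $T_1$ and a compact open subgroup $C_I\subset I$ with $C'':=T_1\times C_I\subset C'$. Let $\Theta_r$ and $d$ be as in Lemma 4.3.2.

We call an element $g\in C'g_{L'}\delta^aC_0$ *$r$-good* if every coset of $\Theta_r$ in $\Theta_0$ contains some $\gamma$ with $\gamma g\in\Omega(\pi^aL)$. This condition is right $C_0$-invariant.

*Step 1: most elements are good.* Fix $g\in C'g_{L'}\delta^aC_0\subset\Omega(\pi^aL')$, and let the $\gamma_\beta$ be as in Lemma 3.2. Give $\Theta_r\backslash(T_1\times I)$ its invariant probability measure (Lemma 4.3.1). Fix $\gamma_0\in\Theta_0$ and let $\psi$ be the indicator function of $\Theta_r\gamma_0^{-1}C''$. Its integral $\mu$ is independent of $\gamma_0$, and $\mu\gg p^{-dr}$.

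Let $\bar\psi(\zeta)$ be the average over $\beta$ of $\psi(\zeta\gamma_\beta^{-1})$. The $T_1$-invariant functions of mean zero contain no non-zero $I$-invariant vector. So 2.4 (a) and Lemma 3.2 give
$$\|\bar\psi-\mu\|_2^2\ll\mu\,q^{-\epsilon_1a},\qquad\epsilon_1:=\min(\epsilon_0,\tfrac12).$$
Thus $\bar\psi$ vanishes on a set of measure $\ll q^{-\epsilon_1a}/\mu$. Since $\Theta_rC''$ has measure $\mu$, the proportion of $\kappa\in C''$ with $\bar\psi(\kappa)=0$ is $\ll p^{2dr}q^{-\epsilon_1a}$.

If $\bar\psi(\kappa)\ne0$, then $\gamma\kappa\in C''\gamma_\beta$ for some $\beta$ and some $\gamma\in\gamma_0\Theta_r$. By Lemma 3.1,
$$\gamma\kappa g\in C''g_L\delta^aC_0\subset\Omega(\pi^aL).$$
Summing over the $p^{dr}$ cosets, we see that $\kappa g$ is $r$-good outside a proportion $\ll p^{3dr}q^{-\epsilon_1a}$ of the $\kappa\in C''$.

Put $\epsilon=\epsilon_1/(3d+1)$ and let $r$ be minimal with $p^r\ge q^{\epsilon a}$. For $a$ large this proportion is less than $1/2$. Averaging over $g$, we find that at least half of $C'g_{L'}\delta^aC_0$ is $r$-good.

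*Step 2: good elements give small sections.* Let $g$ be $r$-good and let $\eta\in\mathfrak B$. The group $G$ acts on the integral tower. So, in an integral trivialization,
$$\Psi(\zeta,\zeta'):=\Phi(\zeta\tau g,\ \zeta'\tau'g)$$
is an analytic function on ${\bf D}\times{\bf D}$ with $|\Psi|\le1$.

By (1), each $\gamma\in\Theta_0$ commutes with $\tau$ and $\tau'$. Hence the series $f$ of Lemma 4.3.2 (b) satisfies
$$|f({\bf u}(\gamma))|=|\Phi_{\gamma g}(\eta)|_{\mathfrak p}.$$
As $g$ is $r$-good, $f$ has a zero in every class modulo $p^r$. Lemma 2.1 gives $|\Phi_g(\eta)|_{\mathfrak p}\le|p|^{p^r}$.

Thus Lemma 5.2 applies to $L'$ with $E\gg q^{\epsilon a}$, and (4) concludes. $\square$

**5.5. Corollary.** *For $H$ large there are $A\ll\log H$ and a non-zero admissible $\Phi$ such that, for every lattice $L\subset V_\lambda$, the section $\Phi$ vanishes on $\Omega(\pi^aL)$ for all sufficiently large $a$.*

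*Proof:* As $x$ is generic, the planes $P'\in{\rm Im}(\varrho)P$ span $V_\lambda$. Choose a basis of $V_\lambda$ each of whose vectors lies in such a plane. In the dual basis, each elementary matrix, and each diagonal matrix with a single entry different from $1$, fixes some $P'^\perp$ pointwise. These matrices generate ${\bf GL}(V_\lambda)$. Hence any two lattices are joined by a finite chain in which neighbours are $P'$-linked for some $P'$.

Fix a lattice $L_0$ and a chain from $L_0$ to $\pi L_0$. Let $c,\epsilon$ be valid in Proposition 5.4 for all links of this chain. Put
$$a_0=\lceil(2/\epsilon)\log_qH\rceil,\qquad E=\lceil H^2\rceil,\qquad A=\lceil c_1\log H\rceil.$$
Since $R\ge2^A$, Lemma 5.3 applies to $(L_0,a_0,E)$ if $c_1$ is a large constant and $H$ is large. It gives a non-zero $\Phi$ that vanishes on $\Omega(\pi^{a_0}L_0)$.

For $H$ large, (4) holds for all $a\ge a_0$. By induction, $\Phi$ vanishes on $\Omega(\pi^aL_0)$ for all $a\ge a_0$. For any other $L$ we use a chain from $L_0$ to $L$. The inequalities (4) for this chain hold once $a$ is large. $\square$

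## 6. Proof of the Main Theorem

Let $\Phi$ be as in Corollary 5.5. Write $\tilde x=[z,\kappa]$ and $\tilde x'=[z',\kappa']$, with $z,z'\in X$ and $\kappa,\kappa'\in C_V$. Fix $z_W\in X_W$. Put $z_1=(z,z_W)$ and $z_2=(z',z_W)$ in $X^\sharp$. Let
$$\Phi^0(\zeta_1,\zeta_2):=\Phi([\zeta_1,\kappa],[\zeta_2,\kappa']).$$
This is a non-zero holomorphic automorphic form on $X^\sharp\times X^\sharp$.

**6.1. Vanishing on a real orbit.** Let $g\in G$. By Lemma 3.3 and Corollary 5.5, $\Phi_{gu(t)}=0$ for $|t|$ large. Apply 2.4 (b) to the square of ${\rm Res}_{F/{\bf Q}}{\bf Spin}(V^\sharp)$. Its first part gives $\Phi_g=0$.

So $\Phi$ vanishes on the orbit of $([z_1,\kappa],[z_2,\kappa'])$ under the diagonal action of $G$. The group $G$ is generated by unipotent subgroups. The second part of 2.4 (b) gives a ${\bf Q}$-subgroup ${\bf L}$ of the square such that
$$(\kappa g\kappa^{-1},\kappa'g\kappa'^{-1})\in{\bf L}({\bf Q}_\ell)\quad\text{for all }g\in G,\tag{5}$$
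and such that $\Phi^0$ vanishes on ${\bf L}({\bf R})^+(z_1,z_2)$. By (5), each of the two projections of ${\bf L}$ contains a geometric simple factor. As they are defined over ${\bf Q}$, both projections are surjective.

**6.2. The Hecke correspondence.** By analytic continuation, $\Phi^0$ vanishes on the connected component through $(z_1,z_2)$ of the part of the orbit ${\bf L}({\bf C})(z_1,z_2)$ that lies in $X^\sharp\times X^\sharp$. By 2.4 (c), this component lies in a weakly special orbit ${\bf M}({\bf R})^+(z_1,z_2)$ on which $\Phi^0$ vanishes.

This orbit is proper and surjects onto both factors. By Goursat's lemma it is the graph of the holomorphic automorphism of $X^\sharp$ induced by an automorphism $\theta$ of ${\rm Res}_{F/{\bf Q}}{\bf PSO}(V^\sharp)$. In particular $\theta z_1=z_2$.

The group ${\bf L}({\bf R})^+$ preserves this graph. So the adjoint image of ${\bf L}^0$ lies in the graph of $\theta$: this is clear on the non-compact factors, and it follows on all factors by rationality. By (5), $\theta$ acts on the factor at $\lambda$ as conjugation by $\kappa'\kappa^{-1}\in C_V$. Hence $\theta$ is $F$-linear and inner, so $\theta\in{\bf PSO}(V^\sharp)(F)^+$.

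Moreover $\theta$ centralizes ${\bf Spin}(W)$ and normalizes ${\bf Spin}(V)$. It induces an element $\theta_V\in{\bf PSO}(V)(F)^+$ with $\theta_Vz=z'$ and ${\rm den}(\theta_V)\ll{\rm den}(\theta)$.

**6.3. End of the proof of Theorem 4.4.** Fix a congruence subgroup $\Gamma^\sharp\subset{\bf PSO}(V^\sharp)(F)^+$ that contains the image of $\Delta\cap C_0$. The form $\Phi^0$ is automorphic for a subgroup of index $\ll R^2$ in $\Gamma^\sharp\times\Gamma^\sharp$. The product of its translates is a non-zero form for $\Gamma^\sharp\times\Gamma^\sharp$ which vanishes on the graph of $\theta$. Its weight is $e\ll AR^2\le H^{O(1)}$.

Take a point at which the Petersson norm of this form is maximal. By Cauchy's estimate, the form has no zero on a product $B_1\times B_2$ of balls of radius $\gg1/e$ around that point. So the Hecke translate of $B_1$ by $\theta$ misses $B_2$ in $\Gamma^\sharp\backslash X^\sharp$.

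Apply 2.4 (d) to the indicator functions of the images of $B_1$ and $B_2$. We get
$$\big({\rm vol}(B_1)\,{\rm vol}(B_2)\big)^{1/2}\ll{\rm den}(\theta)^{-\epsilon}.$$
Both volumes are $\gg e^{-2\dim X^\sharp}$. Therefore ${\rm den}(\theta)\le H^{O(1)}$. $\square$

**6.4. End of the proof of the Main Theorem.** The Hecke correspondence of $\theta_V$ is finite étale over $Y_1$ in both directions. Its Galois closures are dominated by a principal congruence cover of level $\ll{\rm den}(\theta_V)^{O(1)}$. By Theorem 4.4 they have degree at most $H^{O(1)}$. Lemma 2.3 gives
$$H=h(x')\le h(x)+O(\log H).$$
As $x$ is fixed and $H\to\infty$, this is a contradiction. So $Y(K)$ has only finitely many generic points. $\square$

**6.5. Proof of Proposition 1.4.1.** Let $B$ be generated by anticommuting elements ${\bf i},{\bf j}$. Take ${\bf i}^2\in F$ totally negative, and take ${\bf j}^2=\beta\in F$ negative exactly at the places of type (c). On $V=B^n$ consider the form $\sum_r\bar x_ra_r{\bf i}y_r$, with $a_r\in F^\times$. At a real place that splits $B$, each summand is a definite binary form whose sign is governed by $a_r$. So the $a_r$ can be chosen to realize the prescribed types.

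Left multiplication by ${\bf j}$ is a similitude with multiplier $\beta$ and reduced norm $(-\beta)^n$. As $n$ is odd, it defines an involution $\vartheta$ in the second component of ${\bf PO}(V)(F)$. It acts by inversion on the maximal torus $(F({\bf i})^1)^n$. This torus is compact at all real places, so it fixes a unique point $z_0\in X$. The complex structure at $z_0$ is given by an element of the image of this torus in the adjoint group. Hence $\vartheta$ is an antiholomorphic involution of $X$ that fixes $z_0$.

Choose $\Gamma$ stable under $\vartheta$. The variety $\Gamma\backslash X$ is of general type and has a model over $\bar{\bf Q}$. So $\vartheta$ descends it to a variety $Y$ over a real number field.

Fix $\lambda$ as in 1.3 (iii). The isomorphism class of the natural ${\bf PO}(V)(k)$-local system on $Y_{\bar{\bf Q}}$ is fixed by complex conjugation. By Subsection 4.1 it is also fixed by an open subgroup of the Galois group. This local system has no non-trivial automorphisms, so it descends to a real number field $K$. This defines $\rho$.

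The composite $\pi_1(Y)\to{\bf PO}(V)/{\bf PSO}(V)$ is a character of ${\rm Gal}(\bar{\bf Q}/K)$. Evaluating at the real point $z_0$ shows that it is non-trivial on complex conjugation. This proves (a).

For (b), choose a finite morphism $Y\to{\bf P}^{\dim Y}$ over $K$. We use Serre's form of Hilbert irreducibility for $\ell$-adic Lie extensions [23, Sect. 10.6]. Outside a thin set of $K$-points, the fibre is a closed point whose Galois image is all of ${\rm Im}(\rho)$. The complement of a thin set is dense in ${\bf P}^{\dim Y}({\bf R})$, and the image of $Y({\bf R})$ has non-empty interior. So a Zariski dense set of these closed points has a real embedding over $K$. $\square$
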